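\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ima}{Im}

\newtheorem{definition}{Definition}
\newtheorem*{theorem}{Main Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{coro}{Corollary}

\title[From point vortices to touching patches]{Counter-rotating vortex pairs for active scalar equations: from point vortices to touching patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

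\begin{abstract}
We study counter-rotating pairs of simply connected patches for the Euler equations and the $(\hbox{SQG})_\alpha$ equations with $\alpha\in(0,1)$. Hmidi and Mateu constructed a local curve of such pairs near two point vortices, and numerical experiments for the Euler equations suggest that it ends with two touching patches. We prove that, for every $\alpha\in[0,1)$, the curve can be continued until the gap closes and that all its limit points are touching pairs. For the Euler equations we show in addition that the curve is parametrized analytically by the flux constant, that it converges to a single pair with right contact angles, and that together with this limit it contains all the pairs of Morse index one. In particular, the energy maximizing Sadovskii patch is unique. The proofs combine force balances on parts of the patch, analytic global bifurcation and a nodal argument for the linearized operator.
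\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns steadily translating patches for the generalized surface quasi-geostrophic equations
\begin{equation}\label{sqg}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad v=-\nabla^\perp (K*\theta),\qquad
K(z)=\begin{cases}-\log|z|,&\alpha=0,\\ \frac1\alpha|z|^{-\alpha},&0<\alpha<2.\end{cases}
\end{equation}
Here $z=x+iy$ and $\nabla^\perp=(-\partial_y,\partial_x)$. The function $K$ is the kernel of $(-\Delta)^{-1+\frac\alpha2}$, up to a positive factor that we absorb in the time variable. The value $\alpha=0$ gives the Euler equations, and $\alpha=1$ gives the SQG equation.

Two point vortices of opposite circulations travel at constant speed. Deem and Zabusky \cite{DZ} and Pierrehumbert \cite{P} computed pairs of patches with the same behavior. Their experiments, together with those of \cite{Sad,ST}, led to the following conjecture, which is recalled in \cite{HM}: \emph{there is a curve of translating symmetric pairs of simply connected patches that starts from two point vortices and ends with two patches touching at a right angle.}

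Both ends of this picture are now well documented. Hmidi and Mateu \cite{HM} obtained the beginning of the curve for $\alpha\in[0,1)$ by the implicit function theorem. Their pairs consist of strictly convex patches of radius $\EE\le\EE_0$ at a fixed distance, and they treated corotating pairs as well. The construction was extended to $\alpha\in[1,2)$ in \cite{CQZZ}, and the uniqueness of concentrated Euler pairs was studied in \cite{CQZZ2}. At the other end, touching pairs are known as Sadovskii patches. For $\alpha=0$ they were constructed by Huang and Tong \cite{HT} through a fixed point argument, and by Choi, Jeong and Sim \cite{CJS} as maximizers of the energy; see also \cite{ACJSW}. Qin, Sim and Woo \cite{QSW} proved that the maximizers are convex. Del Pino, Musso and Wei \cite{DMW} gave a computer-assisted construction of a nondegenerate Sadovskii patch. It was left open whether these patches coincide, see \cite[Section 1.5]{QSW}. For $\alpha\in(0,2)$, Bai, Xue and Xue \cite{BXX} showed that touching pairs bounded by a graph exist exactly when $\alpha<1$.

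Much less is known between the two ends. For $\alpha=0$, Garc\'ia and Haziot \cite{GH} continued the local curve in the class of polar graphs. They proved that the minimum of two quantities tends to zero along it: the angular velocity of the fluid on the boundary, and the distance between the patches. Whether the patches really come into contact is mentioned as an open problem in \cite{BXX}, and in the work of Qin and Zhan \cite{QZ} on the analogous question for vortex rings. We know of no global continuation for $\alpha>0$.

Our purpose is to prove the conjecture, and a version of it for all $\alpha\in(0,1)$. We first fix the setting. Let $\HH=\{y>0\}$ and, for a bounded function $\omega$ with bounded support in $\HH$, put
$$
\phi_\omega(z)=\int_\HH G(z,z')\,\omega(z')\,dz',\qquad G(z,z')=K(z-z')-K(z-\overline{z'}).
$$
We write $\phi_D$ when $\omega=\chi_D$. A \emph{Steiner set} is a bounded set of the form $\{z\in\HH:\ |x|<\ell(y)\}$.

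\begin{definition}
A pair is a triple $(D,U,\kappa)$, where $D$ is a nonempty Steiner set, $U>0$, $\kappa\ge0$ and
\begin{equation}\label{pair}
D=\{z\in\HH:\ \psi(z)>0\},\qquad \psi=\phi_D-Uy-\kappa .
\end{equation}
It is called separated if $\kappa>0$, and touching if $\kappa=0$.
\end{definition}

Let $D^*$ be the mirror image of $D$ in the horizontal axis. Since $\chi_D\nabla^\perp\psi=\nabla^\perp\psi_+$ in $\HH$, the datum $\chi_D-\chi_{D^*}$ generates a weak solution of \eqref{sqg} that moves horizontally with speed $U$. The number $\kappa$ is the flux constant. We shall see in Proposition \ref{structure} that $D$ is always simply connected, that $D$ and $D^*$ are at a positive distance if $\kappa>0$, and that they share a segment if $\kappa=0$. Pairs are preserved by the dilations
$$
(D,U,\kappa)\mapsto(\lambda D,\lambda^{1-\alpha}U,\lambda^{2-\alpha}\kappa).
$$
A sequence of pairs is said to converge if $(U,\kappa)$ converges, $\chi_D$ converges in $L^1$ and $\overline D$ converges in the Hausdorff distance.

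Set $\Gamma=\partial D\cap\HH$. When $\alpha=0$, the \emph{index} of a pair is the Morse index of the second variation
\begin{equation}\label{form}
\mathcal Q(h,h)=\int_\Gamma|\nabla\psi|\,h^2\,|dz|-\int_\Gamma\int_\Gamma G(z,z')h(z)h(z')\,|dz|\,|dz'|,\qquad h\in C_c(\Gamma),
\end{equation}
that is, the largest dimension of a subspace on which $\mathcal Q$ is negative definite. It is always at least one. Our main result reads as follows.

\begin{theorem}
Let $\alpha\in[0,1)$.
\begin{enumerate}[(i)]
\item There is a curve $s\in(0,\infty)\mapsto(D_s,U_s,\kappa_s)$ of separated pairs with $|D_s|=\pi$, an initial arc of which consists, up to similarities, of the counter-rotating pairs of \cite{HM}. The boundaries $\partial D_s$ are $C^1$ Jordan curves without stagnation points, and they depend continuously on $s$ in the $C^1$ topology. Moreover,
$$
\lim_{s\to\infty}\operatorname{dist}(D_s,D_s^*)=0,
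$$
and every sequence $s_n\to\infty$ has a subsequence along which the pairs converge to a touching pair.
\item Let $\alpha=0$. For every $\kappa\ge0$ there is exactly one pair $(D(\kappa),1,\kappa)$ of index one. It depends analytically on $\kappa\in(0,\infty)$ and continuously on $\kappa\in[0,\infty)$. Up to dilations, the curve of (i) is the family $\{D(\kappa):\kappa>0\}$. It converges to the touching pair $D(0)$, whose free boundary meets the axis at right angles.
\end{enumerate}
\end{theorem}

\begin{coro}\label{cor}
Let $\alpha=0$. The maximizer of $\int\omega\,\phi_\omega$ under the constraints $0\le\omega\le1$ and $\int y\,\omega\le1$ is unique up to horizontal translations. This maximizer and the patch of \cite{DMW} are both dilates of $D(0)$. In particular $D(0)$ is convex, by \cite[Theorem 1.5]{QSW}.
\end{coro}

We add some comments on the scope of these statements.

\begin{remark}
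The range of $\alpha$ is that of \cite{HM}. In view of the nonexistence theorem of \cite{BXX}, one cannot expect a touching limit for $\alpha\ge1$.
\end{remark}

\begin{remark}
For $\alpha=0$, all the pairs $D(\kappa)$, $\kappa\geq0$, are nondegenerate modulo horizontal translations, see Proposition \ref{nondeg}. Thus the curve has no turning point in $\kappa$ and no secondary bifurcation. The counter-rotating branch of \cite{GH} is contained in it, and could stop before the contact only if the patches ceased to be polar graphs. We do not use such a representation.
\end{remark}

\begin{remark}
Several questions are not settled here. We do not prove that the intermediate patches are convex, we do not exclude Euler pairs of higher index away from the curve, and for $\alpha>0$ we do not prove that the limit point is unique. The corotating pairs of \cite{HM} are not considered.
\end{remark}

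Let us outline the proof. The curve could stop before the contact for three reasons: a stagnation point appears at the top or the bottom of the patch, a neck pinches off, or the patch becomes long and thin. We exclude all three for arbitrary pairs. The method is to cut the patch along horizontal and vertical lines and to integrate $\nabla\psi$ over the pieces. The contribution of a piece to its own motion reduces to that of its image, and most of the other contributions have a sign because the horizontal sections are centered intervals. Part (i) then follows from analytic global bifurcation.

For part (ii) we show that a pair of index one is nondegenerate. If the linearized operator had an even null function $v$, Courant's nodal argument would apply to all the functions $v+c\,\partial_x\psi$. This forces the quotient $\partial_yv/\partial_x\partial_y\psi$ to be monotone on the positive horizontal axis. By Chebyshev's integral inequality, the monotonicity contradicts the identity obtained by moving the patch vertically. Hence the index, which equals one near the point vortices, cannot change. The general scheme of proving uniqueness through the nodal domains of a second eigenfunction is classical, see \cite{Lin}.

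Section \ref{prelim} collects the properties of the kernel and two known theorems. Section \ref{model} describes the geometry of an arbitrary pair, and Section \ref{bounds} contains the a priori bounds. The two parts of the Main Theorem are proved in Sections \ref{global} and \ref{euler}.

\medskip
{\bf Notation.} From now on $\alpha\in[0,1)$ and $\beta=\frac{1-\alpha}2$. The letters $c,C$ stand for positive constants whose values may vary. We write $dz$ for area, $|dz|$ for arc length, $n=(n_1,n_2)$ for the outer normal, and $\TT=\RR/2\pi\mathbb Z$. For a Steiner set $D$ we put $a=\inf_Dy$, $b=\sup_Dy$ and $L=\sup\ell$. Its horizontal sections are called rows.

\section{Preliminaries and tools}\label{prelim}

\subsection{The kernel}
Let $p(r,t)=t\,(r^2+t^2)^{-1-\frac\alpha2}$. Then $G(z,z')=g(x-x';y,y')$, where
\begin{equation}\label{G}
g(r;y,y')=\int_{|y-y'|}^{y+y'}p(r,t)\,dt,\qquad\hbox{and also}\qquad G(z,z')=\int_{|z-z'|}^{|z-\overline{z'}|}\frac{d\rho}{\rho^{1+\alpha}}\cdot
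\end{equation}
Thus $g$ is even in $r$ and strictly decreasing in $|r|$, and
\begin{equation}\label{Gb}
\frac{2yy'}{|z-\overline{z'}|^{2+\alpha}}\le G(z,z')\le\frac{2yy'}{|z-z'|^{2+\alpha}},\qquad
\partial_yG=p(x-x',y+y')-p(x-x',y-y').
\end{equation}
For any bounded measurable set $A\subset\HH$, exchanging $z$ and $z'$ gives
\begin{equation}\label{self}
\int_A\partial_x\phi_A=0,\qquad\int_A\partial_y\phi_A=\int_Af_A,\qquad\hbox{with}\quad f_A(z)=\int_Ap(x-x',y+y')\,dz'.
\end{equation}

We have $|\nabla K(z+h)-\nabla K(z)|\le C|h|^\beta(|z|^{\beta-2}+|z+h|^{\beta-2})$, and $|z|^{\beta-2}$ has uniformly bounded integrals over the horizontal strips of height one. Hence, if $0\le\omega\le1$ is supported in such a strip,
\begin{equation}\label{holder}
|\nabla\phi_\omega(z)-\nabla\phi_\omega(z')|\le C|z-z'|^\beta .
\end{equation}
We write $\omega_n\rightharpoonup\omega$ for the weak-$*$ convergence of functions with values in $[0,1]$ and supports in a fixed disc. By \eqref{holder} it implies the uniform convergence of $\phi_{\omega_n}$, $\nabla\phi_{\omega_n}$ and $\phi_{\omega_n}/y$ on $\HH$.

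A \emph{Steiner density} is a nonzero function $0\le\omega\le1$ with bounded support, which is even in $x$ and nonincreasing in $|x|$. For such a function and for $x,y>0$,
\begin{equation}\label{mono}
-\partial_x\phi_\omega(z)=\int_0^\infty\!\!\int_0^\infty|\partial_rg(r;y,y')|\,\big[\omega(x-r,y')-\omega(x+r,y')\big]\,dr\,dy'>0,
\end{equation}
since the bracket is nonnegative and does not vanish almost everywhere. The same argument applies to $K*\omega$.

The interaction of two rows is computed with the formula
\begin{equation}\label{rows}
\int_{-\ell_1}^{\ell_1}\int_{-\ell_2}^{\ell_2}h(x-x')\,dx'dx=\int_{|\ell_1-\ell_2|}^{\ell_1+\ell_2}\int_{-\rho}^{\rho}h(r)\,dr\,d\rho,
\end{equation}
valid for even $h$, and with the next lemma.

\begin{lemma}\label{k}
For $\rho,t>0$, the function $k(\rho,t)=\int_{-\rho}^\rho p(r,t)\,dr$ is increasing and concave in $\rho$, and strictly decreasing and convex in $t$. The function $x\mapsto\int_{-\rho}^\rho p(x-r,t)\,dr$ is even and strictly decreasing in $|x|$.
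\end{lemma}

\begin{proof}
The claims about $\rho$ and $x$ hold because $p$ is positive, even in $r$ and decreasing in $|r|$. Moreover,
$$
k(\rho,t)=t^{-\alpha}\int_{-\rho/t}^{\rho/t}(1+r^2)^{-1-\frac\alpha2}dr,\qquad-\partial_tk=\frac{\alpha k}t+\frac{2\rho}{(\rho^2+t^2)^{1+\frac\alpha2}}\cdot
$$
The last expression is positive and therefore decreasing in $t$.
\end{proof}

\subsection{Two known results}
The first one is a special case of the symmetry theorems of G\'omez-Serrano, Park, Shi and Yao \cite{GPSY}.

\begin{known}\label{disc}
If $D\subset\CC$ is bounded by a $C^1$ Jordan curve on which $K*\chi_D$ is constant, then $D$ is a disc.
\end{known}

The second one is a variant, due to Chen, Walsh and Wheeler \cite[Theorem 6.1]{CWW}, of the theory of Dancer and of Buffoni and Toland \cite{BT}. See also \cite[Theorem B.1]{HW} for open sets that are not products.

\begin{known}\label{cww}
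Let $\mathcal X,\mathcal Y$ be Banach spaces, $\mathcal O\subset(0,\infty)\times\mathcal X$ an open set and $\mathcal F:\mathcal O\to\mathcal Y$ a real analytic map such that $\partial_\xi\mathcal F(\EE,\xi)$ is Fredholm of index zero at every zero of $\mathcal F$. Let $\mathcal C_{\rm loc}=\{(\EE,\xi_\EE):0<\EE<\EE_0\}$ be a continuous curve of zeros along which $\partial_\xi\mathcal F$ is invertible, and assume that $\xi_\EE$ converges as $\EE\to0$. Then $\mathcal C_{\rm loc}$ extends to a continuous curve of zeros $s\in(0,\infty)\mapsto P(s)$ such that $P(s)\notin\mathcal C_{\rm loc}$ for large $s$. Moreover, either
$$
\|P(s)\|+\operatorname{dist}(P(s),\partial\mathcal O)^{-1}\to\infty\quad\hbox{as } s\to\infty,
$$
or this quantity is bounded along a sequence $s_n\to\infty$ for which $P(s_n)$ has no convergent subsequence.
\end{known}

\section{Geometry of steady pairs}\label{model}

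In this section we show that the free boundary of a pair has no singular point in $\HH$. By \eqref{mono}, such a point could only lie on the vertical axis. We treat first the tips and then the necks. For $\alpha=\kappa=0$, the arguments of Lemma \ref{tips} and of inequality \eqref{top} appear in \cite[Lemma 2.4]{QSW}. When $\kappa>0$, a further balance is needed for the necks.

\subsection{The velocity at the tips}

\begin{lemma}\label{tips}
Let $D$ be a nonempty open Steiner set, and assume that $\psi=\phi_D-Uy-\kappa$ vanishes on $\partial D$ for some $U,\kappa\in\RR$. Then
\begin{equation}\label{speed}
U|D|=\int_Df_D>0,
\end{equation}
\begin{equation}\label{axis}
\partial_y\psi(0,y)>U\quad\hbox{for } 0\le y\le a,\qquad\partial_y\psi(0,y)<-U\quad\hbox{for } y\ge b.
\end{equation}
Moreover $\kappa\ge Ua$, and $\kappa=0$ if $a=0$. If $D$ is connected, then $(D,U,\kappa)$ is a pair.
\end{lemma}

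\begin{proof}
Integration on vertical chords gives $\int_D\partial_y\psi=0$, which is \eqref{speed} by \eqref{self}. By Lemma \ref{k}, $f_D<\int k(\ell(y'),y')\,dy'$ in $\HH$, so $U$ is smaller than this integral. For $0\le y\le a$, the convexity of $k$ yields
$$
\partial_y\phi_D(0,y)=\int_a^b\big[k(\ell(y'),y'+y)+k(\ell(y'),y'-y)\big]dy'\ge2\int_a^bk(\ell(y'),y')\,dy'>2U.
$$
For $y\ge b$, its monotonicity yields
$$
\partial_y\phi_D(0,y)=\int_a^b\big[k(\ell(y'),y+y')-k(\ell(y'),y-y')\big]dy'<0 .
$$
This proves \eqref{axis}. The points $(0,a)$ and $(0,b)$ belong to $\partial D$ and $\psi(0,0)=-\kappa$, which gives the claims about $\kappa$. By \eqref{mono} and \eqref{axis} we have $\psi\le0$ for $y\notin(a,b)$. If $D$ is connected, then $\ell(y)>0$ and $\psi(\ell(y),y)=0$ for $a<y<b$, and \eqref{pair} follows from \eqref{mono}.
\end{proof}

Every pair satisfies the assumptions of this lemma.

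\subsection{Absence of pinching}
Consider a pair, take $t>0$ and set $D^+=D\cap\{y>t\}$. By \eqref{Gb}, \eqref{rows} and Lemma \ref{k}, each row below the level $t$ gives a nonpositive contribution to $\int_{D^+}\partial_y\phi_D$. The contribution of $D^+$ is $\int_{D^+}f_{D^+}$. Therefore
\begin{equation}\label{top}
\int_\RR\psi_+(x,t)\,dx=-\int_{D^+}\partial_y\psi\ge|D^+|\,\big(U-F(t)\big),\qquad F(t)=\int_t^\infty k(\ell(y'),y'+t)\,dy'.
\end{equation}

\begin{lemma}\label{neck}
For every pair, $\ell>0$ on $(a,b)$.
\end{lemma}

\begin{proof}
Assume that $\ell(t)=0$ for some $t\in(a,b)$. After a dilation, $t=\frac12$. Then \eqref{top} gives $U\le F(\frac12)$. We shall get the opposite inequality from the lower part of the patch. Set
$$
A=D\cap\{y<\tfrac12,\ |x|<1\},\qquad B=D\cap\{y<\tfrac12,\ |x|\ge1\}.
$$
We have $|A|>0$. Since $\psi_+$ vanishes on the lines $y=0$ and $y=\frac12$, we also have $\int_A\partial_y\psi=0$, that is,
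\begin{equation}\label{low}
U|A|=\int_A\big(f_A+\partial_y\phi_B\big)+\int_A\partial_y\phi_{D^+}.
\end{equation}
Fix a row of $A$, of height $y$ and half-width $d\le1$.

\emph{First term.} Let $y'$ be the height of a row that meets $B$. Its part $\{|x'|<1\}$ lies in $A$, so its contribution to $f_A+\partial_y\phi_B$ is at least
$$
\int_{|x'|<1}p(x-x',y+y')\,dx'-\int_{|x'|>1}p(x-x',\tau)\,dx',\qquad\tau=|y-y'|<\tfrac12 .
$$
This function decreases in $|x|$. Its mean over $(-d,d)$ is thus at least its mean over $(-1,1)$, which is $I_1-I_2$ with
$$
I_1=\frac12\int_0^2k(\rho,y+y')\,d\rho,\qquad I_2=\int_0^\infty\min(r,2)\,p(r,\tau)\,dr .
$$
Since $y+y'<1$ and $\alpha<1$,
$$
I_1\ge\frac12\int_0^2k(\rho,1)\,d\rho\ge\int_0^2\frac{2-r}{(1+r^2)^{3/2}}\,dr=\sqrt5-1>1.23 .
$$
The integral $I_2$ is convex in $\alpha\in[0,1]$. At $\alpha=1$ it is at most $1$. At $\alpha=0$ it is at most $\frac\tau2\log(1+\frac4{\tau^2})+\tau$, which increases on $(0,\frac12]$ up to $\frac14\log17+\frac12<1.21$. Hence $I_1>I_2$. The other rows contribute only to $f_A\geq0$, so the first integral in \eqref{low} is nonnegative.

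\emph{Second term.} Consider a row of $D^+$, of height $y'>\frac12$ and half-width $l>0$. By \eqref{rows} and the convexity of $k$, its mean contribution to $\partial_y\phi_{D^+}$ on our row is at least twice the mean over $(-d,d)$ of $\int_{-l}^lp(x-x',y')\,dx'$. This mean is again smallest for $d=1$, which gives the lower bound
$$
I_3=\int_{|1-l|}^{1+l}k(\rho,y')\,d\rho .
$$
If $l\ge1$, then $I_3\ge k(l,y')>k(l,y'+\frac12)$. If $l<1$, we use $k(\rho,y')\ge\min(\rho,1)\,k(1,y')$ and $2\sqrt{1+y'^2}<3(y'+\frac12)$ to get
$$
I_3\ge\frac32\,l\,k(1,y')\ge\frac{3l}{y'^{\alpha}\sqrt{1+y'^2}}>\frac{2l}{(y'+\frac12)^{1+\alpha}}\ge k(l,y'+\tfrac12).
$$
So the second integral in \eqref{low} exceeds $F(\frac12)|A|$. Thus $U>F(\frac12)$, a contradiction.
\end{proof}

The next statement summarizes what we have obtained.

\begin{proposition}\label{structure}
Let $(D,U,\kappa)$ be a pair. Then $D$ is simply connected, $\ell$ is positive and $C^1$ on $(a,b)$, the zero set of $\psi$ in $\HH$ is $\Gamma$, and $\nabla\psi\neq0$ on $\Gamma$. The function
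$$
u(x)=\partial_y\psi(x,0)=2f_D(x,0)-U
$$
is even and decreases strictly on $[0,\infty)$ from $u(0)>U$ to $-U$. Let $x_*$ be its positive zero.
\begin{enumerate}[(i)]
\item If $\kappa>0$, then $a>0$ and $\Gamma$ is a $C^1$ Jordan curve.
\item If $\kappa=0$, then $a=0$, $\ell(0^+)=x_*$ and $\overline D=\{z\in\overline\HH:\ \psi/y\ge0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Combine \eqref{mono} with Lemmas \ref{k}, \ref{tips} and \ref{neck}. For (ii), note that $\psi/y$ extends continuously to $\overline\HH$ with trace $u$. It is strictly decreasing in $|x|$, and on the vertical axis it has the sign of $b-y$.
\end{proof}

\section{A priori bounds and compactness}\label{bounds}

\subsection{Pairs cannot be thin}
The aim of this subsection is the following estimate.

\begin{proposition}\label{fat}
There is a constant $C$, depending only on $\alpha$, such that $(\diam D)^2\le C|D|$ for every pair.
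\end{proposition}

We start with two consequences of \eqref{holder}.

\begin{lemma}\label{cuts}
Consider a pair with $b-a\le1$, and put $m(t)=|D\cap\{|x|<1,\ y>t\}|$. Then
\begin{equation}\label{cut1}
\int_\RR\psi_+(x,t)\,dx\le C\ell(t)^{2+\beta}\qquad\hbox{for all } t>0.
\end{equation}
If $0<\xi<1$ and $m(\frac14)<\frac\xi2$, then
\begin{equation}\label{cut2}
\big|D\cap\{\xi<x<1,\ y>\tfrac12\}\big|\le C_\xi\,m(\tfrac14)^{1+\frac\beta2}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{holder} and $\partial_x\psi(0,t)=0$.

The set $\{y>\frac14:\ell(y)>\xi\}$ has measure $h\le m(\frac14)/2\xi<\frac14$. So the components of $\{y:\psi(\xi,y)>0\}$ that meet $(\frac12,\infty)$ have total length at most $h$. Each of them contains a zero of $\partial_y\psi(\xi,\cdot)$, and \eqref{holder} gives
$$
Ch^{2+\beta}\ge\int_{1/2}^\infty\psi_+(\xi,y)\,dy=-\int_R\partial_x\phi_D,\qquad R=D\cap\{x>\xi,\ y>\tfrac12\}.
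$$
In the last integral, the contribution of $D\cap\{y\le\frac12\}$ is nonnegative by \eqref{mono}, and that of $R$ vanishes by \eqref{self}. Every other point of $D$ lies to the left of $R$ and contributes a nonnegative amount. We keep only $z\in R_1=R\cap\{x<1\}$ and $z'$ in the reflection of $R_1$ in the vertical axis. For these points $2\xi<x-x'<2$, $|y-y'|\le1$ and $4yy'\ge1$, so that
$$
-\partial_xG=(x-x')\Big[|z-z'|^{-2-\alpha}-\big(|z-z'|^2+4yy'\big)^{-1-\frac\alpha2}\Big]\ge c\,\xi .
$$
Hence $c\,\xi|R_1|^2\le Ch^{2+\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fat}]
Assume that $|D|/(\diam D)^2\to0$ along a sequence of pairs, whose index we omit. After extraction, $\diam D/b$ is either bounded below by some $\delta\in(0,1)$ or tends to zero.

\medskip
{\bf Part I: $\diam D\ge\delta b$.} We normalize $b=1$ and let the constants depend on $\delta$. Put $\lambda=U+\kappa=\phi_D(0,1)$, and note that $\phi_D\ge\lambda y$ in $D$.

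\emph{Step 1: $\lambda\le CU$.} Fix $z\in D$ and let $r_0=\delta y/2$. Since $D$ is connected, it meets each circle $\{|w-z|=r\}$ with $r<r_0$. So the maximum of $\phi_D$ on such a circle is at least $\lambda y/2$. We claim that, for all $z'\in\HH$,
\begin{equation}\label{avg}
\frac1{r_0}\int_0^{r_0}\sup_{|w-z|=r}G(w,z')\,dr\le Cy\,p(x-x',y+y').
\end{equation}
If $|z-z'|\ge y$, then $|w-z'|\ge\frac16|z-\overline{z'}|$, and \eqref{Gb} applies. If $|z-z'|<y$, then $G(w,z')$ is at most the integral of $\rho^{-1-\alpha}$ between $\big|r-|z-z'|\big|$ and $4y$. The mean in $r$ of this quantity is at most $Cy^{-\alpha}$, while $y\,p(x-x',y+y')\ge cy^{-\alpha}$. This proves \eqref{avg}. Integrating over $z'\in D$ we find $\lambda\le Cf_D(z)$, and \eqref{speed} gives $\lambda\le CU$.

\emph{Step 2: $U\ge c$.} Assume that $U\to0$ along a subsequence. By \eqref{Gb} and Step 1, $m(\frac14)\le C\phi_D(0,1)\le CU$. For $t\ge\frac12$ we have $F(t)\le C_0m(t)$, because $k(\rho,\tau)\le C\min(\rho,1)$ for $\tau\ge1$. Thus, as long as $\frac12\le t<1$ and $m(t)\le U/2C_0$, the inequalities \eqref{top} and \eqref{cut1} give
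$$
-m'(t)=2\min(\ell(t),1)\ge c\,\big(Um(t)\big)^{\frac1{2+\beta}} .
$$
Since $m(t)>0$ for $t<1$, integration shows that $1-t\le CU^{\frac\beta{2+\beta}}$ for these values of $t$. Fix $\xi\in(0,\frac12)$. For small $U$ we conclude that $m(1-\xi)\ge U/2C_0$. By \eqref{cut2}, only $o(U)$ of this area lies in $\{|x|>\xi\}$. Therefore, by \eqref{G},
$$
\lambda=\phi_D(0,1)\ge\frac U{4C_0}\int_{2\xi}^1\frac{d\rho}{\rho^{1+\alpha}}\cdot
$$
This contradicts Step 1 if $\xi$ was chosen small enough.

\emph{Step 3: a bound on the impulse.} We use the identities associated with horizontal and vertical stretching, as is done in \cite{BXX} for touching pairs. Let $E=\int_D\phi_D$, $I=\int_Dy$ and $S=\int_D\psi$. Integration by parts gives $\int_Dx\,\partial_x\psi=\int_Dy\,\partial_y\psi=-S$, and the homogeneity of $G$ gives $\int_Dz\cdot\nabla\phi_D=-\frac\alpha2E$. Hence $2S=\frac\alpha2E+UI$. Adding $S\le E-UI$, we obtain
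$$
E-2S\ge\frac{1-\alpha}3\,E\ge\frac{1-\alpha}3\,UI .
$$
On the other hand, $E-2S=E+2\int_Dx\,\partial_x\phi_D$ is the integral over $D\times D$ of $\partial_r(rg)$, evaluated at $r=x-x'$. For $y,y'\leq1$ we have $\rho\,g(\rho;y,y')\le C\min(1,\rho^{-1})$. So \eqref{rows} yields
$$
E-2S=\int_0^1\!\!\int_0^1\int_{|\ell(y)-\ell(y')|}^{\ell(y)+\ell(y')}2\rho\,g(\rho;y,y')\,d\rho\,dy\,dy'\le C\log(2+L).
$$
By Step 2, $I\le C\log(2+L)$.

\emph{Step 4: conclusion.} In the strip $\{0<y<1\}$ we have $|\partial_yG|\le C\min(|z-z'|^{-1-\alpha},|z-z'|^{-2})$. Thus, for $z\in D$ and $R\ge1$,
$$
c\le U\le\frac{\phi_D(z)}y\le\frac CR+C\,\big|D\cap\{z':|x'-x|<R\}\big|^\beta .
$$
For a fixed large $R$, the last area is bounded below. In particular $|D|\ge c$. If $L>R$, we let $x\to L$ and find that $\{\ell\geq L-R\}$ has measure at least $c$, whence $I\ge c\,(L-R)$. By Step 3, $L\le C$. This contradicts $|D|/(\diam D)^2\to0$.

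\medskip
{\bf Part II: $\diam D/b\to0$.} We normalize $\diam D=1$, so that $a\to\infty$ and $M=|D|\to0$. On the convex hull of $D$, the gradient of the image potential $K*\chi_{D^*}$ is $o(M)$. In particular $f_D=o(M)$ there, and $U=o(M)$. After extraction, $M^{-1}\chi_{D-ia}$ converges to a probability measure $\nu$. By \eqref{cut2}, $\nu$ is carried by the vertical axis.

Suppose that $\nu(\{y<t_1\})>0$ and $\nu(\{y>t_2\})>0$ for some $t_1<t_2$. Choose $t\in(a+t_1,a+t_2)$ with $\ell(t)\le CM$. Then \eqref{cut1} and the equality in \eqref{top} give
$$
CM^{2+\beta}\ge-\int_{D^+}\partial_y\psi\ge\int_{D^+}\int_{D\setminus D^+}p(x-x',y-y')\,dz'dz-\int_{D^+}f_D\ge cM^2,
$$
which is impossible. So $\nu$ is a Dirac mass at some point $z_*$.

As $M\to0$, the curves $\partial D-ia$ contain points that tend to $z_*$. Since $K\ge0$ on the unit disc, it follows that $M^{-1}\max_{\partial D}K*\chi_D\to\infty$. On the other hand, $\partial D$ is connected and has diameter one, so it meets all the circles of radius $r<\frac12$ about a point $z_0\in\partial D$. Hence
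$$
\min_{\partial D}K*\chi_D\le2\int_D\int_0^{1/2}K\big(r-|z'-z_0|\big)\,dr\,dz'\le CM .
$$
But $\psi=0$ on $\partial D$, so the oscillation of $K*\chi_D$ on $\partial D$ is $o(M)$. This is a contradiction.
\end{proof}

\subsection{Limits of pairs}

\begin{proposition}\label{compact}
Let $(D_n,U_n,\kappa_n)$ be pairs with $|D_n|=\pi$. After extraction, one of the following holds.
\begin{enumerate}[(i)]
\item The sequence $a_n$ is bounded and the pairs converge to a pair. If the limit is separated, the boundaries converge in $C^1$.
\item $a_n\to\infty$, $U_n\to0$, and $\partial D_n-ia_n$ converges in $C^1$ to a circle of radius one.
\end{enumerate}
\end{proposition}

\begin{proof}
The diameters are bounded by Proposition \ref{fat}. Assume first that $a_n$ is bounded. By \eqref{speed}, $U_n$ stays in a compact subset of $(0,\infty)$, and $\kappa_n\le\sup\phi_{D_n}\le C$. So we may assume that $(U_n,\kappa_n)$ converges and that $\chi_{D_n}\rightharpoonup\omega$, a Steiner density. Then $\psi_n\to\psi=\phi_\omega-Uy-\kappa$ in $C^1_{\rm loc}$. By \eqref{mono} the zero set of $\psi$ is negligible. Hence $\omega=\chi_{\{\psi>0\}}$, the convergence holds in $L^1$, and the limit is a pair. The remaining claims follow from Proposition \ref{structure}. Indeed, if $\kappa>0$, then $\psi$ vanishes in $\overline\HH$ only on $\Gamma$, where $\nabla\psi\ne0$. If $\kappa=0$, we use that $\phi_{D_n}/y>U_n$ on $D_n$ and that $\phi_{D_n}/y$ converges uniformly.

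If $a_n\to\infty$, then $U_n\to0$ by \eqref{speed}. In the same way, $\psi_n(\cdot+ia_n)$ converges in $C^1_{\rm loc}(\CC)$ to $\psi=K*\chi_D-{\rm const}$, where $D=\{\psi>0\}$ is a Steiner set of area $\pi$. No empty row separates two parts $D^\pm$ of $D$, for otherwise
$$
0=-\int_{D^+}\partial_y\psi=\int_{D^+}\int_{D^-}p(x-x',y-y')\,dz'dz>0 .
$$
Also $\partial_y\psi>0$ for $y\le a$ and $\partial_y\psi<0$ for $y\ge b$. So the zero set of $\psi$ is a Jordan curve on which $\nabla\psi\neq0$. It is a circle by Theorem \ref{disc}.
\end{proof}

\section{Existence of the global curve}\label{global}

\subsection{Regularity of the functional $\mathcal F$}
In this section we normalize the perimeter to $2\pi$ and parametrize the boundary by arc length from its lowest point. Let
$$
X=\big\{\gamma\in C^1(\TT;\CC):\ \gamma(-t)=-\overline{\gamma(t)},\ \gamma(0)=0\big\},\qquad Y=C_{\rm odd}(\TT;\RR)\times C_{\rm even}(\TT;\RR).
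$$
Let $\mathcal O$ be the open set of all $(\EE,U,\gamma)\in(0,\infty)\times\RR\times X$ with the following properties: $\gamma$ is a positively oriented $C^1$ embedding with $\gamma'(0)>0$, the curve $\gamma+i/\EE$ lies in $\HH$, and the domain $D$ that it bounds satisfies
$$
q:=-n\cdot\nabla(\phi_D-Uy)>0\quad\hbox{on }\partial D .
$$
We define $\mathcal F=(\mathcal F_1,|\gamma'|^2-1):\mathcal O\to Y$, where $\mathcal F_1$ is the derivative in $t$ of $\phi_D-Uy$ along $\gamma+i/\EE$. By Green's formula,
$$
\mathcal F_1(t)=\int_\TT K\big(\gamma(t)-\gamma(\tau)\big)\Ima\big(\gamma'(t)\overline{\gamma'(\tau)}\big)\,d\tau+\EE^{1+\alpha}\mathcal R(t)-U\Ima\gamma'(t),
$$
$$
\mathcal R(t)=\int_\TT\frac{K\big(2i+\EE(\gamma(t)-\overline{\gamma(\tau)})\big)-K(2i)}\EE\,\Ima\big(\gamma'(t)\gamma'(\tau)\big)\,d\tau .
$$
At a zero of $\mathcal F$ we choose $\kappa$ so that $\psi=0$ on $\partial D$, and then $\nabla\psi=-qn$ there. The formulas make sense for $\EE=0$, and $\mathcal F(0,0,\gamma_0)=0$ for the circle $\gamma_0(t)=i(1-e^{it})$.

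\begin{proposition}\label{fred}
The map $\mathcal F$ is real analytic on $\mathcal O$, and $\partial_{(U,\gamma)}\mathcal F$ is Fredholm of index zero. Near $(0,0,\gamma_0)$, both $\mathcal F$ and $\partial_{(U,\gamma)}\mathcal F$ are continuous up to $\EE=0$, and $\partial_{(U,\gamma)}\mathcal F(0,0,\gamma_0)$ is an isomorphism.
\end{proposition}

\begin{proof}
The quotient $d_\gamma(t,\tau)=\frac{\gamma(t)-\gamma(\tau)}{e^{it}-e^{i\tau}}$ defines a bounded linear map from $X$ to $C(\TT^2)$, and it does not vanish when $\gamma$ is an embedding. The kernel $K(\gamma(t)-\gamma(\tau))$ equals $K(e^{it}-e^{i\tau})|d_\gamma|^{-\alpha}$ if $\alpha>0$, and $K(e^{it}-e^{i\tau})-\log|d_\gamma|$ if $\alpha=0$. Since $K(e^{it}-e^{i\tau})$ is integrable in $\tau$, the first term of $\mathcal F_1$ is analytic. The kernel of $\mathcal R$ is not singular, so $\mathcal R$ is analytic up to $\EE=0$.

When we differentiate $\mathcal F_1$ in a direction $h\in X$, the terms in which $\gamma'(t)$ is replaced by $h'(t)$ add up to $h'\cdot\nabla\psi$. The other terms form a compact operator. Indeed, cutting off the region $|t-\tau|<\delta$ changes them by $O(\delta^\beta)$ in norm, and what remains is compact by Ascoli's theorem. So, modulo compact operators,
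$$
\partial_\gamma\mathcal F\,h=\big(h'\cdot\nabla\psi,\ 2h'\cdot\gamma'\big).
$$
The map $h\mapsto h'$ is an isomorphism from $X$ onto a hyperplane of $Z=\{w\in C(\TT;\CC):w(-t)=\overline{w(t)}\}$. Since $q>0$, the vectors $\nabla\psi$ and $\gamma'$ are independent, and $w\mapsto(w\cdot\nabla\psi,2w\cdot\gamma')$ is an isomorphism from $Z$ onto $Y$. Thus $\partial_\gamma\mathcal F$ has index $-1$, and $\partial_{(U,\gamma)}\mathcal F$ has index zero. The same holds at $(0,0,\gamma_0)$.

Let $(V,h)$ be in the kernel at this point, and write $h=h_1n+h_2\gamma_0'$, with $h_1$ even and $h_2$ odd. The two linearized equations say that
$$
\int_\TT K(e^{it}-e^{i\tau})h_1(\tau)\,d\tau-qh_1(t)+V\cos t\quad\hbox{is constant},\qquad h_2'+h_1=0 .
$$
For $j\ge1$ the numbers $\lambda_j=\int_\TT K(1-e^{it})\cos jt\,dt$ are positive and satisfy
$$
\frac{\lambda_{j+1}}{\lambda_j}=\frac{j+\frac\alpha2}{j+1-\frac\alpha2}<1 .
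$$
See \cite[Lemma 2]{HH} for $\alpha>0$; for $\alpha=0$ we have $\lambda_j=\pi/j$. Green's formula gives $q=\lambda_1$. Hence $V=0$ and $h_1=c_0+c_1\cos t$. The second equation gives $c_0=0$ and $h_2=-c_1\sin t$. So $h$ is constant, and $h=h(0)=0$.
\end{proof}

\subsection{Persistence of the Steiner symmetry}
Every separated pair of perimeter $2\pi$ is a zero of $\mathcal F$ in $\mathcal O$, with $\EE=1/a$. The next lemma gives a converse along continuous curves.

\begin{lemma}\label{open}
The pairs form an open and closed subset of $\mathcal F^{-1}(0)$. This subset contains all the zeros close to $(0,0,\gamma_0)$.
\end{lemma}

\begin{proof}
Consider a zero of $\mathcal F$ and write $z=\gamma(t)+i/\EE$, $z'=\gamma(\tau)+i/\EE$. As $\gamma$ is a symmetric embedding with $\gamma'(0)>0$, we have $x>0$ for $0<t<\pi$. Green's formula for $\partial_x\phi_D$ reads
\begin{equation}\label{n1}
q(t)\,n_1(t)=\int_0^\pi\big[g(x-x';y,y')-g(x+x';y,y')\big]n_1(\tau)\,d\tau .
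\end{equation}
For $t,\tau\in(0,\pi)$ the bracket is positive. It is bounded by $K(z-z')-K(z+\overline{z'})\le C|t-\tau|^{\beta-1}$, uniformly in $\EE$ and locally uniformly in $\gamma$.

If $n_1\ge0$ on $(0,\pi)$, then \eqref{n1} gives $n_1=\Ima\gamma'>0$ there. So $D$ is a connected Steiner set, and we have a pair by Lemma \ref{tips}. The pairs are therefore exactly the zeros with $n_1\ge0$ on $(0,\pi)$, which is a closed condition.

For a zero close to a pair or to $(0,0,\gamma_0)$, the negative part $n_1^-$ of $n_1|_{(0,\pi)}$ is supported within a small distance $\delta$ of $\{0,\pi\}$. Then \eqref{n1} gives $\|n_1^-\|_\infty\le C\delta^\beta\|n_1^-\|_\infty$, and so $n_1^-=0$.
\end{proof}

\subsection{Proof of the Main Theorem-(i)}
By Proposition \ref{fred} and the implicit function theorem, the zeros of $\mathcal F$ near $(0,0,\gamma_0)$ form a curve $\mathcal C_{\rm loc}$, parametrized by $\EE\in(0,\EE_0)$, along which $\partial_{(U,\gamma)}\mathcal F$ is invertible.

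Consider a sequence of pairs of perimeter $2\pi$ with $\inf a_n>0$. Dilating them to area $\pi$ does not decrease $a_n$. By Proposition \ref{compact}, the dilated boundaries converge in $C^1$ after extraction and translation, so the dilation factors converge as well. This has two consequences.
\begin{enumerate}[(a)]
\item After reducing $\EE_0$, every pair of perimeter $2\pi$ with $a>1/\EE_0$ lies on $\mathcal C_{\rm loc}$.
\item For each $\delta>0$, the pairs of perimeter $2\pi$ with $\delta\le a\le1/\delta$ form a compact subset of $\mathcal O$.
\end{enumerate}
The counter-rotating patches of \cite{HM} are convex and symmetric about the line through the two vortices. After a similarity they are pairs, by Lemma \ref{tips}. They depend continuously on their parameter, and $a\to\infty$ as it tends to zero. By (a), they describe an initial arc of $\mathcal C_{\rm loc}$.

Let $s\mapsto P(s)$ be the curve given by Theorem \ref{cww}. By Lemma \ref{open}, it consists of separated pairs. The second alternative of the theorem is excluded by (b). Hence $P(s)$ leaves every compact subset of $\mathcal O$, and by (b) again $a(s)\notin[\delta,1/\delta]$ for large $s$. Since $P(s)\notin\mathcal C_{\rm loc}$ for large $s$, (a) shows that $a(s)\to0$.

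Now dilate $P(s)$ to a pair $(D_s,U_s,\kappa_s)$ of area $\pi$. If the distance from $D_s$ to the axis were bounded below along a sequence $s_n\to\infty$, Proposition \ref{compact} would bound the dilation factors along a subsequence. This contradicts $a(s_n)\to0$. So this distance tends to zero. By Proposition \ref{compact}, every sequence $s_n\to\infty$ has a subsequence along which the pairs converge. The limit has $a=0$, so it is a touching pair. \qed

\section{Uniqueness and the limiting pair for the Euler equations}\label{euler}

Throughout this section $\alpha=0$. Thus $-\Delta\phi_\omega=2\pi\omega$, and $p/\pi$ is the Poisson kernel of $\HH$. The index and the quotient $\kappa/U^2$ are invariant under dilations.

\subsection{The contact angle}
As in \cite{HT}, the right angle comes from a logarithmic divergence of $\partial_x\psi/y$. We need this divergence in a form that is stable under perturbations.

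\begin{lemma}\label{angle}
Let $(D,U,0)$ be a touching pair. Then $\ell'(y)\to0$ as $y\to0$. If $\omega_n\rightharpoonup\chi_D$ are Steiner densities and $z_n\in\HH$ tends to $(x_*,0)$, then $-\partial_x\phi_{\omega_n}(z_n)/y_n\to\infty$.
\end{lemma}

\begin{proof}
We restrict the integral in \eqref{mono} to $y'>\delta$. There, $|\partial_rg|/y$ converges uniformly to $4ry'(r^2+y'^2)^{-2}$ as $y\to0$. Letting $n\to\infty$ and then $\delta\to0$, we get
$$
\liminf_{n\to\infty}\frac{-\partial_x\phi_{\omega_n}(z_n)}{y_n}\ge J:=\int_0^b\Big[\frac{2t}{(x_*-\ell(t))^2+t^2}-\frac{2t}{(x_*+\ell(t))^2+t^2}\Big]dt>0 .
$$
Next, $\partial_y(\psi/y)$ is bounded. Indeed, the kernel $\partial_y(G/y)$ is homogeneous of degree $-2$. For $y=1$ it is $O(|z-z'|^{-1})$ near $z$, and it is $O(|z-z'|^{-3})$ at infinity because $G$ is odd in $y$. So its norm in $L^1(\HH,dz')$ is a finite constant.

Taking $\omega_n=\chi_D$, we see that $\ell'=-\partial_y(\psi/y)/\partial_x(\psi/y)$ is bounded near $y=0$. Hence $|\ell(t)-x_*|\le Ct$ and $J=\infty$. Both claims follow.
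\end{proof}

\subsection{The linearized operator}
Let $\mathcal H$ be the completion of $C_c^\infty(\HH)$ for the norm $\|v\|^2=\frac1{2\pi}\int|\nabla v|^2$. By Hardy's inequality, it consists of the functions with $\nabla v\in L^2$ and $v/y\in L^2$. Given a pair, let $\sigma$ be the measure $|dz|/|\nabla\psi|$ on $\Gamma$, so that $\nabla\chi_D=\nabla\psi\,\sigma$ in $\HH$. Put
$$
Tv(z)=\int G(z,z')v(z')\,d\sigma(z'),\qquad\hbox{so that}\quad\langle Tv,w\rangle_{\mathcal H}=\int vw\,d\sigma .
$$

\begin{lemma}\label{cont}
The trace map $\mathcal H\to L^2(\sigma)$ is compact. Let $\psi_n=\phi_{\omega_n}-U_ny-\kappa_n$, where $\omega_n\rightharpoonup\chi_D$ are Steiner densities, $U_n\to U$ and $0\le\kappa_n\to\kappa$. For large $n$, $\nabla\psi_n$ does not vanish on the zero set of $\psi_n$ in $\HH$. If $\sigma_n$ and $T_n$ are defined from this zero set as above, then $T_n\to T$ in the operator norm of $\mathcal H$.
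\end{lemma}

\begin{proof}
For the compactness and the convergence, it is enough to show that $\int v_n^2\,d\sigma_n\to\int v^2d\sigma<\infty$ whenever $v_n\to v$ weakly in $\mathcal H$. In $\{y>\delta\}$ the zero sets converge in $C^1$ and $|\nabla\psi_n|$ converges uniformly to a positive function on them. So the usual compactness of traces applies there. This settles the case $\kappa>0$. For $\kappa=0$ it remains to make $\int_{\{y<\delta\}}v^2d\sigma_n$ small compared with $\|v\|^2$, uniformly for large $n$.

Fix a large number $A$. By Lemma \ref{angle}, there is $\eta>0$ such that $|\partial_x\psi_n|\ge Ay$ for $\big||x|-x_*\big|<\eta$, $y<\eta$ and large $n$. In this region the zero set has at most two points at each height, and $d\sigma_n=dy/|\partial_x\psi_n|$. Its contribution is at most
$$
\frac2A\int_0^\infty\sup_xv^2(x,y)\,\frac{dy}y\le\frac CA\,\Big\|\frac vy\Big\|_{L^2}\|\partial_xv\|_{L^2}\le\frac CA\|v\|^2 .
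$$
Now take $\delta<\eta$ small and $n$ large. For $|x|\ge x_*+\eta$ and $0<y<\delta$ we have $\psi_n<0$. For $|x|\le x_*-\eta$ and $y<\delta$ we have $\partial_y\psi_n\ge c_\eta$. There the zero set is a graph over $x$, with $d\sigma_n\le dx/c_\eta$. Since $v^2(x,y)\le\delta\int|\partial_yv|^2dy$, it contributes at most $C_\eta\delta\|v\|^2$. The same bounds hold for $\sigma$, and they show along the way that $\nabla\psi_n\neq0$ on the zero set.
\end{proof}

Thus $T$ is compact, self-adjoint and nonnegative on both $\mathcal H$ and $L^2(\sigma)$, with the same positive eigenvalues. For $v=|\nabla\psi|h$, the form \eqref{form} equals $\langle v-Tv,v\rangle_{L^2(\sigma)}$. So the index is the number of eigenvalues of $T$ larger than one.

We shall also use Lemma \ref{cont} for differences. Let $\psi_0,\psi_1$ be two functions of the form considered there, both close to $\psi$. The functions $\psi_\vartheta=(1-\vartheta)\psi_0+\vartheta\psi_1$ have the same form, and differentiation in $\vartheta$ gives
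\begin{equation}\label{secant}
\chi_{\{\psi_1>0\}}-\chi_{\{\psi_0>0\}}=\int_0^1(\psi_1-\psi_0)\,\sigma_\vartheta\,d\vartheta\qquad\hbox{in }\mathcal D'(\HH).
\end{equation}

The functions $\partial_x\phi_D$, $\partial_y\phi_D-2f_D$ and $z\cdot\nabla\phi_D-2\phi_D$ vanish on the axis and at infinity, and have square integrable gradients. So they belong to $\mathcal H$. Applying $-\frac1{2\pi}\Delta$ to them in $\HH$ gives $\partial_x\chi_D$, $\partial_y\chi_D$ and $z\cdot\nabla\chi_D$. Since $\nabla\psi\in L^2(\sigma)$, we obtain the following identities in $L^2(\sigma)$:
\begin{equation}\label{three}
(1-T)\,\partial_x\psi=0,\qquad(1-T)\,\partial_y\psi=2f_D-U,\qquad(1-T)(z\cdot\nabla\psi)=Uy+2\kappa .
\end{equation}
For $\kappa=0$, the first and the third are used in \cite{DMW}. The third shows that the index is at least one, because
\begin{equation}\label{neg}
\int(Uy+2\kappa)\,z\cdot\nabla\psi\,d\sigma=-\int_D(3Uy+4\kappa)\,dz<0 .
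\end{equation}

\subsection{Nondegeneracy}

\begin{proposition}\label{nondeg}
For a pair of index one, separated or touching, the kernel of $1-T$ is spanned by $\partial_x\psi$.
\end{proposition}

\begin{proof}
An element $w\in\mathcal H$ of the kernel is continuous in $\HH$. It is harmonic in $D$ and in $\HH\setminus\overline D$, which are both connected. It is smooth up to the axis, except possibly at $\pm x_*$ when $\kappa=0$. In that case these two points are always omitted below.

\emph{Step 1: nodal domains.} We claim that $w$ has at most two nodal domains. Let $Q(v,v')=\langle v-Tv,v'\rangle_{\mathcal H}$, and suppose that $\Omega_1,\Omega_2,\Omega_3$ are distinct nodal domains. The functions $w_j=w\chi_{\Omega_j}$ belong to $\mathcal H$. They satisfy $Q(w_i,w_j)=0$ for $i\neq j$, and $Q(w_j,w_j)=Q(w,w_j)=0$. Some nontrivial combination $\tilde w$ of $w_1$ and $w_2$ is orthogonal to the first eigenfunction of $T$. On the orthogonal complement of that eigenfunction $Q\ge0$, so $\tilde w$ is in the kernel. Now $\int w_3^2\,d\sigma=\|w_3\|^2>0$. Hence the open set $\Omega_3$ meets $\Gamma$, and so it meets both $D$ and $\HH\setminus\overline D$. As $\tilde w$ vanishes on $\Omega_3$, it vanishes identically, which is absurd.

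The claim has two consequences. First, an element of the kernel that is odd in $x$ has a constant sign for $x>0$. Unless it is zero, it cannot be orthogonal to $\partial_x\psi$ in $L^2(\sigma)$. So the odd part of the kernel is spanned by $\partial_x\psi$. Second,
\begin{equation}\label{four}
\partial_yw(\cdot,0)\ \hbox{cannot take strictly alternating signs at four points of the axis.}
\end{equation}
Otherwise $\{w>0\}$ and $\{w<0\}$ would both be connected, and they would contain two disjoint arcs in $\HH$ with interlaced endpoints on the axis.

\emph{Step 2: two identities.} Assume now that the kernel contains an even function $v\ne0$, and set
$$
N(x)=\partial_yv(x,0)=2\int p(x-x',y')\,v(z')\,d\sigma(z').
$$
This function is even. It is not identically zero, since otherwise unique continuation would give $v=0$ outside $D$, and then $v=Tv=0$. By \eqref{three}, $v$ is orthogonal in $L^2(\sigma)$ to $2f_D-U$ and to $Uy+2\kappa$. As $2f_D-U$ is the Poisson integral of $u$, Fubini's theorem gives
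\begin{equation}\label{id1}
\int_0^\infty u\,N\,dx=0 .
\end{equation}
For $\kappa=0$, Fubini's theorem is justified as follows. The function $|u|$ is bounded, belongs to $C^{1/2}$ and vanishes at $\pm x_*$. So its Poisson integral is $O(y^{1/2})$ on $\Gamma$, and it lies in $L^2(\sigma)$ because $d\sigma\le C\,dy/y$ near the axis.

The second orthogonality relation describes $N$ at infinity. Since $v$ is even, we have $N(x)=2x^{-2}\int yv\,d\sigma+O(x^{-4})$. Moreover $\int_\RR N=2\pi\int v\,d\sigma$ when $\kappa>0$. Therefore
\begin{equation}\label{id2}
\lim_{x\to\infty}x^2N(x)=-\frac{4\kappa}{\pi U}\int_0^\infty N\,dx\quad\hbox{if }\kappa>0,\qquad N(x)=O(x^{-4})\quad\hbox{if }\kappa=0 .
\end{equation}

\emph{Step 3: a monotone quotient.} Hopf's lemma applied to $\partial_x\psi$ gives $u'(x)<0$ for $x>0$. Also $u'(x)\sim-4x^{-3}\int_Dy$ at infinity. Set $\rho=N/|u'|$ for $x>0$. The function $w=v+c\,\partial_x\psi$ is in the kernel for every $c\in\RR$, and
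$$
\partial_yw(\pm x,0)=|u'(x)|\,\big(\rho(x)\mp c\big),\qquad x>0 .
$$
It follows that
\begin{equation}\label{peak}
\hbox{there are no } 0<x_1<x_2<x_3 \hbox{ with }\rho(x_2)>\max\big(0,\rho(x_1),\rho(x_3)\big).
\end{equation}
Indeed, a number $c$ between the two sides would produce the signs $+,-,+,-$ at $-x_2,x_1,x_2,x_3$, against \eqref{four}. The same statement holds for $-\rho$. We claim that, after changing the sign of $v$ if necessary,
\begin{equation}\label{claim}
\rho\ \hbox{is nonincreasing and not constant, and}\quad\int_0^\infty N\,dx\ge0 .
\end{equation}

Suppose first that $\rho$ takes both signs. We may assume that $\rho(x_+)>0>\rho(x_-)$ with $x_+<x_-$. By \eqref{peak} for $\pm\rho$, we have $\rho\ge0$ to the left of $x_+$ and $\rho\le0$ to the right of $x_-$. Let $x<x'$ and assume that $\rho(x)<\rho(x')$. If $\rho(x')>0$, the triple $(x,x',x_-)$ violates \eqref{peak}. Otherwise $\rho(x)<0$, and the triple $(x_+,x,x')$ violates \eqref{peak} for $-\rho$. So $\rho$ is nonincreasing, and $\rho\le\rho(x_-)<0$ near infinity. By \eqref{id2} this is impossible if $\kappa=0$, and it gives $\int_0^\infty N\ge0$ if $\kappa>0$.

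Suppose next that $\rho$ has a constant sign, say $\rho\ge0$. By \eqref{id2} this is impossible if $\kappa>0$. If $\kappa=0$, then $\rho\to0$ at infinity, and \eqref{peak} with a large $x_3$ shows that $\rho$ is nonincreasing. It is not constant because $N\not\equiv0$. This proves \eqref{claim}.

\emph{Step 4: conclusion.} By Proposition \ref{structure}, $u$ decreases continuously from $u(0)>U$ to $-U$. The midpoint $\bar u=\frac12(u(0)-U)$ of its range is thus positive, and $\int_0^\infty(u-\bar u)|u'|\,dx=0$. Let $\bar x\in(0,x_*)$ be the point where $u=\bar u$. Since $\rho$ is monotone, $N=\rho|u'|$ is integrable near $x_*$, and \eqref{claim} gives
$$
\int_0^\infty uN\,dx=\bar u\int_0^\infty N\,dx+\int_0^\infty(u-\bar u)\big(\rho-\rho(\bar x)\big)|u'|\,dx>0 .
$$
This contradicts \eqref{id1}.
\end{proof}

\begin{coro}\label{clopen}
The pairs of index one form an open and closed subset of the set of all pairs.
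\end{coro}

\begin{proof}
By Lemma \ref{cont}, the eigenvalues $\mu_1\ge\mu_2\ge\dots$ of $T$ depend continuously on the pair. By \eqref{three} and \eqref{neg}, we always have $\mu_1>1$, and $1$ is an eigenvalue. So index one is the closed condition $\mu_2=1$. By Proposition \ref{nondeg}, it is also the open condition $\mu_3<1$.
\end{proof}

\subsection{Proof of the Main Theorem-(ii)}

\emph{Step 1: the curve has index one.} By Corollary \ref{clopen}, it suffices to consider the pairs of $\mathcal C_{\rm loc}$ with small $\EE$. We show that $\mathcal Q\ge0$ on the functions $h\in L^2(\TT)$ with zero mean. Since $n\to(\sin t,-\cos t)$ as $\EE\to0$, such a function can be written $h=c_1n_1+c_2n_2+h_0$, with $h_0$ orthogonal to $1$, $\cos t$ and $\sin t$. As $\EE\to0$ we have, uniformly,
$$
q\to\pi,\qquad G+\log|e^{it}-e^{i\tau}|-\log\tfrac2\EE\to0 .
$$
Since $\lambda_j\le\frac\pi2$ for $j\ge2$, this gives $\mathcal Q(h_0,h_0)\ge\|h_0\|_{L^2}^2$. By \eqref{three},
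$$
\mathcal Q(n_1,\cdot)=0,\qquad\mathcal Q(n_2,h)=\int_\Gamma(U-2f_D)\,h\,|dz| .
$$
On $\overline D$ we have $\nabla f_D=O(\EE^2)$ and $\partial_yf_D=-\frac\pi4\EE^2+o(\EE^2)$. Hence
$$
\mathcal Q(n_2,n_2)=-2\int_D\partial_yf_D\ge\EE^2,\qquad|\mathcal Q(n_2,h_0)|\le C\EE^2\|h_0\|_{L^2},
$$
and $\mathcal Q(h,h)\ge0$ for small $\EE$.

\emph{Step 2: separated pairs.} Let $\mathcal P$ be the set of separated pairs of index one with $U=1$. We first show that $\kappa:\mathcal P\to(0,\infty)$ is a local homeomorphism with analytic local inverses. Take an element of $\mathcal P$, a symmetric regular $C^1$ parametrization $\gamma$ of its boundary, and a symmetric $C^1$ vector field $e$ transversal to $\gamma'$. For small $h\in C^1_{\rm even}(\TT)$, let $D_h$ be the domain bounded by $\gamma+he$, and put
$$
\mathcal E(h,\kappa)=(\phi_{D_h}-y-\kappa)\circ(\gamma+he)\in C^1_{\rm even}(\TT).
$$
The derivative of $\mathcal E$ in $t$ is the expression $\mathcal F_1$, and its value at $t=0$ is a contour integral of the same kind. As in Proposition \ref{fred}, $\mathcal E$ is analytic, and $(\partial_h\mathcal E\,h)'=(e\cdot\nabla\psi)h'$ modulo a compact operator. So $\partial_h\mathcal E$ is Fredholm of index zero. If $h$ is in its kernel, then $v=|\nabla\psi|\,h\,e\cdot n$ is even and $Tv=v$. By Proposition \ref{nondeg}, $h=0$. The analytic implicit function theorem applies, and the solutions it provides belong to $\mathcal P$ by Lemma \ref{open} and Corollary \ref{clopen}.

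In case (i) of Proposition \ref{compact} the quotient $\kappa_n/U_n^2$ has a finite limit, whereas in case (ii) we have $\kappa_n/U_n^2\ge a_n/U_n\to\infty$. Consequently, the pairs with $U=1$ and $0\le\kappa\le C$ form a compact set, and those with large $\kappa$ are dilates of elements of $\mathcal C_{\rm loc}$. In particular $\kappa:\mathcal P\to(0,\infty)$ is proper, so it is a covering map. Each component of $\mathcal P$ is then mapped homeomorphically onto $(0,\infty)$. Thus each component meets the connected subset of $\mathcal P$ formed by the dilates of $\mathcal C_{\rm loc}$, and there is only one component.

This gives the existence, the uniqueness and the analyticity of $D(\kappa)$ for $\kappa>0$. Along the curve of part (i), $\kappa_s/U_s^2$ goes from $\infty$ to $0$. By Step 1, this curve is the whole family, up to dilations.

\emph{Step 3: convergence as $\kappa\to0$.} The limit points of $D(\kappa)$ as $\kappa\to0$ form a nonempty compact connected set of touching pairs of index one. To see that it is a single point, we check that a pair $(D,1,0)$ of index one is isolated among the touching pairs with $U=1$. If $(D_n,1,0)$ converges to it, then \eqref{secant} and Lemma \ref{cont} show that the even functions $v_n=\phi_{D_n}-\phi_D$ satisfy $\|v_n-Tv_n\|=o(\|v_n\|)$. By Proposition \ref{nondeg}, $1-T$ is invertible on even functions. So $v_n=0$ for large $n$.

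We call $D(0)$ the limit of $D(\kappa)$. Its contact angles are right by Lemma \ref{angle}.

\emph{Step 4: uniqueness of the touching pair.} Let $(D,1,0)$ be any touching pair of index one. We shall approximate it by separated pairs. By Corollary \ref{clopen} they have index one, so Steps 2 and 3 will give $D=D(0)$.

Note that $y=\phi_D$ on $\Gamma$, so $y\in L^2(\sigma)$. For even $v\in\mathcal H$ put
$$
\Lambda(v)=\frac{\int vy\,d\sigma}{\int y^2\,d\sigma},\qquad T_0v=T\big(v-\Lambda(v)y\big).
$$
The operator $T_0$ is compact, self-adjoint and nonnegative on the even part of $\mathcal H$. We claim that $\|T_0\|<1$. Otherwise $T_0v=\mu v$ with $\mu\ge1$ and $v\neq0$. Then $w=v-\Lambda(v)y$ is a nonzero element of $L^2(\sigma)$, orthogonal to $y$, with $\langle w-Tw,w\rangle=(1-\mu)\langle w,w\rangle\le0$. By \eqref{three} and \eqref{neg}, the form of $1-T$ is nonpositive on the plane spanned by $w$ and $z\cdot\nabla\psi$. This is impossible, since $T$ has only one eigenvalue $\geq1$ on even functions.

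Fix an open disc centered at the origin and containing $\overline D$. Let $\mathcal B$ be the set of potentials $\varphi=\phi_\omega$, where $\omega$ is a Steiner density vanishing outside this disc and $\|\varphi-\phi_D\|\le\delta$. For small $\delta$, it is a closed convex subset of $\mathcal H$. For $\kappa\ge0$ define
$$
\mathcal M_\kappa(\varphi)=\phi_A,\qquad A=\{z\in\HH:\ \varphi-\Lambda(\varphi)y-\kappa>0\}.
$$
We have $\Lambda(\phi_D)=1$. As $\delta\to0$ we have $\omega\rightharpoonup\chi_D$, so $\varphi/y\to\phi_D/y$ uniformly. Hence, for small $\delta$ and $\kappa$, $A$ is a nonempty Steiner set contained in our disc. On this disc $y$ coincides with an element of $\mathcal H$. So \eqref{secant} and Lemma \ref{cont} give, for $\varphi_0,\varphi_1\in\mathcal B$,
$$
\big\|\mathcal M_\kappa(\varphi_1)-\mathcal M_\kappa(\varphi_0)-T_0(\varphi_1-\varphi_0)\big\|\le o(1)\,\|\varphi_1-\varphi_0\|\qquad\hbox{as }\delta,\kappa\to0 .
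$$
We fix $\delta$ so that the maps $\mathcal M_\kappa$ are uniform contractions for small $\kappa$. Since $\mathcal M_\kappa(\phi_D)\to\phi_D$ as $\kappa\to0$, they send $\mathcal B$ into itself for small $\kappa$, and their fixed points tend to $\phi_D$. A fixed point $\varphi$ gives a pair $(A,\Lambda(\varphi),\kappa)$. For $\kappa>0$ these pairs are separated, and they converge to $(D,1,0)$. This completes the proof. \qed

\subsection{Proof of Corollary \ref{cor}}
By \cite[Theorem 6.1]{ACJSW}, as recalled in \cite[Theorem 1.1]{QSW}, maximizers exist, and after a horizontal translation each of them is the characteristic function of a Steiner set $D=\{\phi_D>Uy\}$ with $U>0$. So it defines a touching pair, and we only have to compute its index.

Let $v,w\in C_c^\infty(\HH)$ satisfy $\int yv\,d\sigma=0$ and $\int yw\,d\sigma\neq0$. By the implicit function theorem there is $c(t)=o(t)$ such that $D_t=\{\psi+tv+c(t)w>0\}$ has the same impulse as $D$. With $\eta_t=\chi_{D_t}-\chi_D$, maximality gives
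$$
0\ge2\int\psi\,\eta_t+\|\phi_{\eta_t}\|^2 .
$$
As $t\to0$ we have $2t^{-2}\int\psi\,\eta_t\to-\int v^2d\sigma$, and $\eta_t/t\to v\sigma$ in $\mathcal D'(\HH)$. By lower semicontinuity, $\int v\,Tv\,d\sigma\le\int v^2d\sigma$. By density, $1-T\geq0$ on the orthogonal complement of $y$ in $L^2(\sigma)$. So the index is one, and $D$ is a dilate of $D(0)$. The dilation factor is fixed by the impulse, which equals one by scaling.

The patch of \cite{DMW} is the region below an even graph, nonincreasing in $|x|$, on which $\phi_D-Uy$ vanishes. It is a touching pair by Lemma \ref{tips}. By \cite[Theorem 1]{DMW}, its form \eqref{form} has exactly one negative direction. So it is a dilate of $D(0)$ as well. \qed

\end{document}
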